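\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Long arithmetic progressions of Carmichael numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every reduced residue class contains arbitrarily long
arithmetic progressions of Carmichael numbers, as conjectured by
Banks. For each $k$ and all large $x$, we find at least $x^{1/5}$ such
progressions of length $k$ below $x$. The same holds, for any integer
$a\neq0$, for the squarefree composite $n$ such that $p-a$ divides
$n-a$ whenever $p$ is a prime factor of $n$; in particular, there are
infinitely many such $n$. The proof combines a version of the
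Green--Tao theorem that is uniform in the modulus with estimates for
products of primes modulo the product of the terms of a random
progression.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results about Carmichael numbers}
A \emph{Carmichael number} is a composite positive integer $n$ such that
$g^n\equiv g\pmod n$ for every integer $g$. By Korselt's criterion, a
composite $n$ has this property exactly when it is squarefree and
$$
p-1\mid n-1\quad\text{for every prime } p\mid n\ .
$$
Alford, Granville, and Pomerance~\cite{AGP} showed that there are more
than $x^{2/7}$ Carmichael numbers up to $x$ when $x$ is large. The
analog of Dirichlet's theorem is also known. Following work of
Matom\"aki~\cite{M}, Wright~\cite{W1} proved that every reduced residue
class contains infinitely many Carmichael numbers, and Larsen~\cite{L}
determined all the residue classes that do so.

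\subsection{Progressions of Carmichael numbers}
We are concerned with the analog of the theorem of Green and
Tao~\cite{GT} that the primes contain arbitrarily long arithmetic
progressions. (Progressions are always understood to have positive
common difference.) Rotkiewicz proved that there are infinitely many
three term progressions of pseudoprimes, and Granville observed that
the prime $k$-tuples conjecture implies the existence of arbitrarily
long progressions of Carmichael numbers; see the survey~\cite{R} for
both results. Under the same conjecture, Banks~\cite{B} found such
progressions in every reduced residue class, and he conjectured that
they exist unconditionally. We know of no earlier unconditional proof
that there are infinitely many progressions of Carmichael numbers, even
of length three.

We prove the conjecture of Banks:

\begin{theorem}\label{T:carmichael}
Let $k\geq3$ and $q\geq1$, and let $b$ be coprime to $q$. There are
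infinitely many arithmetic progressions of length $k$ whose terms are
Carmichael numbers congruent to $b$ modulo $q$.
\end{theorem}

Recall that a composite $n$ is a \emph{pseudoprime to base $g$} if
$g^{n-1}\equiv1\pmod n$. Taking $q=g$ gives:

\begin{corollary*}
For every $g\geq2$, the pseudoprimes to base $g$ contain arbitrarily
long arithmetic progressions.
\end{corollary*}

\subsection{Shifts of Korselt's criterion}
In connection with other primality tests, Alford, Granville, and
Pomerance raised the problem of replacing the two occurrences of $1$ in
Korselt's criterion by other integers. When both are replaced by the
same integer, we use the terminology of~\cite{W2}.

\begin{definition}
Let $a$ be a nonzero integer. A squarefree composite positive integer
$n$ is an \emph{$a$-Carmichael number} if $p-a\mid n-a$ for every prime
$p\mid n$.
\end{definition}

Wright~\cite{W3} showed that there are infinitely many of these for
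$a=-1$. For general $a$ he obtained the same conclusion~\cite{W2},
assuming that the least prime in a reduced class modulo $m$ is
$O(m(\log m)^C)$ for some $C$. The unconditional problem for $|a|\geq2$
is recorded as open in~\cite{L}. It is settled by the next result,
which also contains Theorem~\ref{T:carmichael}.

\begin{theorem}\label{T:main}
Let $a\neq0$, $k\geq3$, $q\geq1$, and $b$ be integers with $(b,q)=1$.
For all sufficiently large $x$, the interval $[1,x]$ contains at least
$x^{1/5}$ pairwise disjoint arithmetic progressions of length $k$ whose
terms are $a$-Carmichael numbers congruent to $b$ modulo $q$.
\end{theorem}

Our progressions have the same shape as the following progression of
Carmichael numbers:
$$
1729\cdot37,\qquad 1729\cdot73,\qquad 1729\cdot109\ .
$$
We look for primes $p_0,\ldots,p_{k-1}$ in arithmetic progression and a
squarefree $M>1$, coprime to them, such that for every $i$
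\begin{equation}\label{E:shape}
p_i-a\mid M-1\qquad\text{and}\qquad p-a\mid p_i-a
\ \text{ for all primes } p\mid M\ .
\end{equation}
Each $Mp_i$ is then an $a$-Carmichael number. For a single prime $p_i$,
this device is used in Wright's conditional proof~\cite{W2}. As
in~\cite{AGP}, the prime factors of $M$ are essentially of the form
$a+dK$, where $d$ runs over the divisors of an integer $L$ whose group
of units has small exponent. We use several multipliers $K$. The idea
of taking two generic multipliers, and using the primes attached to
each to correct the residue modulo the other, appears in~\cite{L},
where the use of two sets of primes is also credited independently to
Wright.

The main difficulty is the first condition in~\eqref{E:shape}. The
Green--Tao theorem gives no control over the factorizations of the
numbers $p_i-a$, and so the relevant groups of units may have exponent
much larger than the number of primes available for building $M$. We
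therefore choose the parameters at random. In Section~\ref{S:primes} we
show that all the primality conditions hold with probability at least a
fixed negative power of $\log L$. In Section~\ref{S:products} we show
that, outside an event of much smaller probability, products of the
available primes occupy a large share of the residue classes to the
troublesome part of the modulus. Kneser's theorem then produces $M$ in
Section~\ref{S:proof}.

\section{Notation and known results}

We write $[X]=\{1,\ldots,X\}$, and the letters $p$ and $\ell$ always
denote primes. As usual, $\phi$ is Euler's function, $\lambda(n)$ is
the exponent of $(\Z/n\Z)^\times$, and $\omega(n)$ and $\Omega(n)$ count
the prime factors of $n$ without and with multiplicity. For a finite
set of primes $\cP$, let $\Pi(\cP)$ be the set of products of distinct
elements of $\cP$, including the empty product $1$. Implied constants
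may depend on $a$, $k$, and $q$.

Besides the Brun--Titchmarsh inequality, we use two facts about the
distribution of primes. The first is \cite[(0.3) and Section~2]{AGP}.
The second follows from a theorem of Friedlander~\cite{F}, which is
also quoted in the introduction of~\cite{AGP}.

\begin{theorem}\label{T:AGP}
\textup{(i)} Let $0<\beta<5/12$. For every large $\xi$ there is a set
$\mathcal{D}_\beta(\xi)$ of $O_\beta(1)$ integers, all larger than
$\log\xi$, such that
$$
\pi(y;m,c)\geq\frac{\pi(y)}{2\phi(m)}
$$
whenever $(c,m)=1$, $1\leq m\leq\min(\xi^\beta,y/\xi^{1-\beta})$, and no
member of $\mathcal{D}_\beta(\xi)$ divides $m$.

\textup{(ii)} For large $N$, there are $\gg N/\log N$ primes
$\ell\leq N$ such that $\ell-1$ has no prime factor larger than
$\sqrt N$.
\end{theorem}

We also use two facts about finite abelian groups. The first is
Kneser's theorem for several sets (see \cite[Chapter~4]{N}). The second
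is due to van Emde Boas and Kruyswijk (see \cite[Theorem~1.1]{AGP}).

\begin{theorem}\label{T:groups}
Let $G$ be a finite abelian group, written multiplicatively.

\textup{(i)} If $U_1,\ldots,U_J\subset G$ are nonempty and $\Gamma$ is
the stabilizer of their product set, then
$|U_1\cdots U_J|\geq\sum_j|U_j|-(J-1)|\Gamma|$.

\textup{(ii)} If $G$ has exponent $m$, then every sequence of more than
$m(1+\log|G|)$ elements of $G$ has a nonempty subsequence with product
$1$.
\end{theorem}

Finally we recall the two halves of the proof of the Green--Tao
theorem. Let $P$ be a large prime, let $z=P^{k^{-1}2^{-k-4}}$, and let
$W$ be the product of the primes up to a bound that tends to infinity
sufficiently slowly with $P$. For $n\in\Z$, put
$$
\nu(n)=\frac{\phi(W)}{W\log z}
\Big(\sum_{d\mid Wn+1,\ d\leq z}\mu(d)\log\frac zd\Big)^2\ .
$$
The following estimate is based on work of Goldston and
Y{\i}ld{\i}r{\i}m. It matters for us that the constant terms are
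unrestricted.

\begin{theorem}[{\bf Green and Tao \cite[Proposition~9.5]{GT}}]
\label{T:GY}
Let $\psi_1,\ldots,\psi_m$ be fixed nonzero linear forms with integer
coefficients, no two of them proportional, where $m\leq k2^{k-1}$. The
average of $\prod_{i}\nu(\psi_i(\mathbf{x})+b_i)$ over the integer points
$\mathbf{x}$ of a box with all sides of length at least $z^{10m}$ is
$1+o(1)$ as $P\to\infty$, uniformly in the box and in the integers
$b_1,\ldots,b_m$.
\end{theorem}

Nonnegative functions $\tilde\nu$ on $\Z/P\Z$, with $P\to\infty$,
satisfy the \emph{$k$-linear forms condition} if
$\prod_{\psi\in\Psi}\tilde\nu(\psi(\mathbf{x}))$ has average $1+o(1)$
over $\mathbf{x}\in(\Z/P\Z)^{2k}$ for every subset $\Psi$ of the
$k2^{k-1}$ forms
\begin{equation}\label{E:forms}
\sum_{i\in[k]\setminus\{j\}}(i-j)\,x_i^{(\epsilon_i)}\ ,\qquad
j\in[k],\quad \epsilon\in\{0,1\}^{[k]\setminus\{j\}}\ .
\end{equation}

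\begin{theorem}[{\bf Conlon, Fox, and Zhao \cite[Theorem~2.4]{CFZ}}]
\label{T:CFZ}
For $k\geq3$ and $\delta>0$ there is $c>0$ with the following property.
If $\tilde\nu$ satisfies the $k$-linear forms condition, $P$ is large,
and $0\leq f\leq\tilde\nu$ has average at least $\delta$, then
$$
\sum_{n,d\in\Z/P\Z}f(n)f(n+d)\cdots f(n+(k-1)d)\geq cP^2\ .
$$
\end{theorem}

\section{Two lemmas}

The first lemma is the form of the Green--Tao theorem that we need. Its
proof follows \cite[Section~9]{GT}, after a translation.

\begin{lemma}\label{L:GT}
Let $k\geq3$ and $\delta>0$, and let $H$ be large in terms of $k$ and
$\delta$. Suppose that $T\subset[H]$ misses a residue class modulo each
prime $\ell\leq H$, and that $|T|\geq\delta H/\log H$. Then $T$ contains
at least $H^2/(\log H)^{k+1}$ arithmetic progressions of length $k$.
\end{lemma}

\begin{proof}
Let $W$ grow so slowly with $H$ that $W\leq\log\log H$ and that
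Theorem~\ref{T:GY} applies with a prime $P\in(4H/W,8H/W]$. By the
Chinese remainder theorem, there is $c\geq0$ such that no element of
$T+c$ has a prime factor up to $H$. Some subset $T'\subset T$ with
$|T'|\geq|T|/\phi(W)$ lies in a single class modulo $W$. Changing $c$
modulo $W$, and keeping it fixed modulo the other primes up to $H$, we
can arrange that $T'+c$ lies in the class $1$ modulo $W$ and still has
no element with a prime factor up to $H$. Write
$$
T'+c=\{W(n+c')+1\colon n\in T''\}\ ,\qquad
T''\subset[0,H/W]\subset[0,P/4)\ .
$$
Define $\tilde\nu$ on $\Z/P\Z$ by $\tilde\nu(n)=\nu(n+c')$ for
$0\leq n<P$. On $T''$ this function equals $\gamma=(\phi(W)/W)\log z$.
Thus $f=\gamma\mathbf{1}_{T''}$ satisfies $0\leq f\leq\tilde\nu$, and its
average is at least $|T|\log z/(WP)\gg\delta$.

We check the linear forms condition. The forms~\eqref{E:forms} involve
different sets of variables, so no two are proportional. Fix an integer
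$Q$ and divide $[0,P)^{2k}$ into $Q^{2k}$ equal cubes. For large $P$,
their sides exceed $z^{10k2^{k-1}}=P^{5/16}$. For each form $\psi$ we
have
$$
\tilde\nu(\psi(\mathbf{x}))=\nu(\psi(\mathbf{x})-jP+c')\ ,\qquad
j=\lfloor\psi(\mathbf{x})/P\rfloor=O(1)\ .
$$
On all but a proportion $O(1/Q)$ of the cubes, $j$ is constant for each
form, and then the required average is $1+o(1)$ by Theorem~\ref{T:GY}.
On the other cubes, we bound each factor by the sum over all possible
$j$, and the same theorem shows that the average is $O(1)$. Letting
$P\to\infty$ and then $Q\to\infty$ gives the condition.

By Theorem~\ref{T:CFZ}, there are $\gg_\delta P^2\gamma^{-k}$ pairs
$(n,d)$ that give a progression modulo $P$ inside $T''$. At most $P$ of
them have $d=0$. Since $T''\subset[0,P/4)$, the others give progressions
of integers, each counted twice. Hence $T$ contains
$\gg_\delta H^2W^{-2}(\log H)^{-k}$ progressions, which suffices.
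\end{proof}

The second lemma allows us to complete a product to one that is
congruent to $1$.

\begin{lemma}\label{L:complete}
Let $A$ and $E$ be positive integers. Let $\cP_1,\ldots,\cP_E$ be
disjoint finite sets of primes not dividing $A$, such that each
$\Pi(\cP_j)$ meets at least $2A/E$ classes modulo $A$. Then for any
integers $n_1,\ldots,n_E$ coprime to $A$, there exist a nonempty
$I\subset[E]$ and $n\in\Pi(\cP_1\cup\cdots\cup\cP_E)$ with
$n\prod_{i\in I}n_i\equiv1\pmod A$.
\end{lemma}

\begin{proof}
Let $U_j$ be the image of $\Pi(\cP_j)$ in $G=(\Z/A\Z)^\times$, and let
$\Gamma$ be the stabilizer of $U_1\cdots U_E$. By
Theorem~\ref{T:groups}(i) we have $|G|\geq2|G|-E|\Gamma|$, so $\Gamma$
has index at most $E$. The set $U_1\cdots U_E$ contains $1$, and hence
contains $\Gamma$. Two of the $E+1$ products $n_1\cdots n_j$, with
$0\leq j\leq E$, lie in the same coset of $\Gamma$. This gives a nonempty
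$I$ with $\prod_{i\in I}n_i\in\Gamma$, and we take $n$ to represent the
inverse of this product.
\end{proof}

\section{Choice of parameters}

We now fix $a,k,b,q$ as in Theorem~\ref{T:main}. After replacing $q$ by
a multiple and $b$ by a lift coprime to it, we may assume that
$2a\mid q$. Let $\eta=2$ if $a$ is odd and $\eta=1$ if $a$ is even. Since
$b$ is odd, $\eta$ divides $b-a$. There is an integer $\kappa$ with
\begin{equation}\label{E:kappa}
\bigl(\kappa(a+\eta\kappa),q\bigr)=1\ .
\end{equation}
Indeed, we need only take $\kappa$ odd and avoid at most two classes
modulo each odd prime factor of $q$.

Let $N$ be a large integer. All asymptotic notation now refers to
$N\to\infty$. Put
$$
w=\lceil(\log N)^2\rceil\ ,\qquad
E_j=\bigl\lceil\exp\bigl(\sqrt N(\log N)^j\bigr)\bigr\rceil
\quad(1\leq j\leq6)\ ,
$$
$$
Z=E_6\ ,\qquad H=4^N\ ,\qquad Y=H^k\ ,\qquad S=Y^5\ .
$$
Note that $N^w=E_1^{o(1)}$, that $E_j=E_{j+1}^{o(1)}$, and that
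$\log Z=o(N/\log N)$.

Call an integer \emph{exceptional} if it belongs to
$\mathcal{D}_{0.415}(X^{17/10})$ for some $X\in\{Z,Y,S\}$. There are
$O(1)$ exceptional integers, all larger than $\sqrt N$. For each
exceptional $f$, let $\ell^j$ be the largest prime power dividing $f$,
and put $g_f=\ell^{\lceil j/5\rceil}$. The numbers $g_f$ tend to infinity
with $N$. Call a positive integer \emph{clean} if it is divisible by
none of them. In particular, $1$ and $\eta q$ are clean.

Let $L$ be the product of those primes in Theorem~\ref{T:AGP}(ii) that
divide neither $q$ nor any $g_f$. Since $5(\lceil j/5\rceil-1)<j$, the
product of a divisor of $L$ and five clean integers has no exceptional
divisor. Moreover,
$$
\omega(L)\asymp N/\log N\ ,\qquad L\leq H\ ,\qquad
\lambda(L)\leq N^{\sqrt N}\leq E_1\ .
$$
The last bound holds because $\lambda(L)$ is a product of at most
$\sqrt N$ prime powers, each at most $N$.

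Let $D$ be the set of divisors of $L$, so that $\log|D|\asymp N/\log N$,
and let $D_0=\{d\in D\colon d\leq Z^{7/10}\}$. Counting the divisors with
exactly $j=\lfloor\frac7{10}\log Z/\log N\rfloor=N^{1/2+o(1)}$ prime
factors, we get
\begin{equation}\label{E:D0}
|D_0|\geq(\omega(L)/j)^j=Z^{7/20+o(1)}\ .
\end{equation}
For $B\subset D$ and $K\geq1$, let $\cP(B,K)$ be the set of primes of the
form $a+\eta dK$ with $d\in B$.

We choose
$$
K_0\in[Z]\ ,\qquad K_1,K_2\in[Y]\ ,\qquad s\in[S]\ ,\qquad u,v\in[H]
$$
independently and uniformly at random. For $0\leq i<k$, set
$$
t_i=u+iv\ ,\qquad p_i=a+\eta LK_0K_1K_2\,s\,t_i\ ,
$$
and let
$$
R=t_0\cdots t_{k-1}\ ,\qquad A=RK_0K_1K_2s\ ,\qquad A^*=\eta qLA\ .
$$
We have $t_i\leq kH$ and $R\leq k^kY$, and $t_i$ takes any given value
with probability at most $1/H$. An event is \emph{negligible} if its
probability is $O_C(N^{-C})$ for every $C$. When the event depends on
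auxiliary data, this bound is required to be uniform in them.

\begin{lemma}\label{L:typical}
Outside a negligible event, the following hold:
\begin{enumerate}
\item[(T1)] $\Omega(n)\leq w$ for each
$n\in\{K_0,K_1,K_2,s,t_0,\ldots,t_{k-1}\}$;
\item[(T2)] $K_1,K_2>\sqrt Y$;
\item[(T3)] $\cP(D,K_1)$ and $\cP(D,K_2)$ are disjoint subsets of
$(kH,S]$, and none of their elements divides $A^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $X\leq S$, the proportion of $n\in[X]$ with $\Omega(n)>w$ is at most
\begin{equation}\label{E:Omega}
\Big(\frac23\Big)^w\sum_{n\leq X}\frac{(3/2)^{\Omega(n)}}{n}
\leq\Big(\frac23\Big)^w\prod_{\ell\leq X}\Big(1-\frac3{2\ell}\Big)^{-1}
\ll\Big(\frac23\Big)^wN^{3/2}\ .
\end{equation}
This gives (T1), and (T2) is clear.

Suppose that $j\in\{1,2\}$ and $K_j>\sqrt Y\geq H^{3/2}$. Every
$p\in\cP(D,K_j)$ then lies in $(kH,S]$, and so does not divide
$\eta qLRK_0$. It does not divide $K_j$, since it would then divide $a$.
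Conditionally on $K_j$, the probability that some such $p$ divides
$K_{3-j}$ or $s$ is at most $2|D|/H$. Finally, the probability that
$dK_1=d'K_2$ for some $d,d'\in D$ is at most $|D|^2/Y$. Since
$|D|=e^{o(N)}$, this proves (T3).
\end{proof}

\section{The primality conditions}\label{S:primes}

\begin{proposition}\label{P:primes}
With probability at least $N^{-k-9}$, the numbers $p_0,\ldots,p_{k-1}$
are primes congruent to $b$ modulo $q$, and
\begin{equation}\label{E:rich}
|\cP(D_0,K_0)|\geq\frac{|D_0|}{N^2}\ ,\qquad
|\cP(D,K_j)|\geq\frac{|D|}{N^2}\quad(j=1,2)\ .
\end{equation}
\end{proposition}

We first record a consequence of Theorem~\ref{T:AGP}(i).

\begin{lemma}\label{L:Linnik}
There is a constant $c_1>0$ with the following property. Let
$X\in\{Z,Y,S\}$. Let $e\leq X^{7/10}$ be coprime to $q$, and suppose that
$e$ is the product of a divisor of $L$ and at most four clean integers.
Let $c$ be an integer with $(a+\eta c,q)=1$. Then there are at least
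$$
c_1\,\frac{e}{\phi(e)}\cdot\frac{X}{\log X}
$$
clean integers $n\in[X]$ such that $en\equiv c\pmod q$,
$\phi(n)/n\geq c_1$, and $a+\eta en$ is prime.
\end{lemma}

\begin{proof}
Write $V=eX/(\phi(e)\log X)$, and let $\mathcal{N}$ be the set of
$n\in[X]$ for which $en\equiv c\pmod q$ and $a+\eta en$ is prime. The
integers $a+\eta en$ with $en\equiv c\pmod q$ form one class modulo
$m=\eta qe$. This class is reduced, because $2a\mid q$ and
$(e,q)=(a+\eta c,q)=1$. The modulus $m$ has no exceptional divisor. We
apply Theorem~\ref{T:AGP}(i) with $\beta=0.415$, $\xi=X^{17/10}$, and
$y=\eta eX$. This is permitted, since $\xi^\beta=X^{0.7055}$ and
$\xi^{1-\beta}=X^{0.9945}\leq X/q$. All but $O(1)$ of the primes so
obtained correspond to $n\in[X]$. Hence $|\mathcal{N}|\gg V$.

For $g\leq\sqrt X$, the number of multiples of $g$ in $\mathcal{N}$ is at
most
$$
\pi(3eX;eg,a)\ll\frac{eX}{\phi(eg)\log X}\leq\frac{V}{\phi(g)}\ ,
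$$
by the Brun--Titchmarsh inequality (or trivially, if $(a,g)>1$). For
$g>\sqrt X$, it is at most $X/g$. It follows that only $o(V)$ elements of
$\mathcal{N}$ fail to be clean. It also follows that
$$
\sum_{n\in\mathcal{N}}\log\frac n{\phi(n)}
\leq\sum_{n\in\mathcal{N}}\sum_{\ell\mid n}\frac1{\ell-1}
\ll\sum_{\ell\leq\sqrt X}\frac V{(\ell-1)^2}
+\sum_{\ell>\sqrt X}\frac X{\ell(\ell-1)}\ll V\ .
$$
Thus, if $c_1$ is small enough, at least half of the elements of
$\mathcal{N}$ satisfy $\phi(n)/n\geq c_1$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:primes}]
Call a value of $K_j$ \emph{suitable} if it is clean, is coprime to $q$,
and satisfies the corresponding inequality in~\eqref{E:rich}. Apply
Lemma~\ref{L:Linnik} with $X=Y$, $c=\kappa$, and $e=d$, and sum over
$d\in D$. Using~\eqref{E:kappa}, we get
$$
\frac1Y\sum_{\substack{K\in[Y]\text{ clean}\\(K,q)=1}}
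\frac{|\cP(D,K)|}{|D|}\geq\frac{c_1}{\log Y}\ .
$$
Every summand is at most $1$. Hence each of $K_1$ and $K_2$ is suitable
with probability at least $c_1/\log Y-N^{-2}\geq N^{-2}$. The same
argument, with $Z$ and $D_0$, applies to $K_0$. So all three are suitable
with probability at least $N^{-6}$.

Fix suitable values, and put $F=LK_0K_1K_2$. For $s\in[S]$, let
$$
T_s=\{t\in[H]\colon a+\eta Fst\text{ is a prime congruent to $b$ modulo
$q$}\}\ ,
$$
$$
\theta(s)=\frac{\phi(\eta Fs)}{\eta Fs}
\geq\frac12\cdot\frac{\phi(F)}F\cdot\frac{\phi(s)}s\ .
$$
There are $\gg H$ clean integers $t\in[H]$ coprime to $q$. For each of
them, we apply Lemma~\ref{L:Linnik} with $X=S$, $c=(b-a)/\eta$, and
$e=Ft\leq H^2ZY^2\leq Y^3$. Since $e/\phi(e)\geq F/\phi(F)$ and
$\log S=5k\log H$, summing over $t$ gives
$$
\frac1S\sum_{s\in[S]}\theta(s)|T_s|\geq\frac{2\delta H}{\log H}
$$
for some $\delta>0$ depending only on $a$, $k$, and $q$. As
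$\theta(s)|T_s|\leq H$, with probability $\gg1/N$ we have both $s>2H$ and
$\theta(s)|T_s|\geq\delta H/\log H$.

Fix such an $s$. The primes $a+\eta Fst$ with $t\in T_s$ exceed $H$, so
$T_s$ misses a class modulo every prime $\ell\leq H$ not dividing
$\eta Fs$. For each prime $\ell\mid\eta Fs$ in turn, delete from the
current set its least populated class modulo $\ell$. At least
$\theta(s)|T_s|$ elements remain, and Lemma~\ref{L:GT} applies to them.
Thus $t_0,\ldots,t_{k-1}$ all lie in $T_s$ with probability at least
$(\log H)^{-k-1}$ over the choice of $u$ and $v$. The product of the
three probabilities is $\gg N^{-k-8}$.
\end{proof}

\section{Products of primes in residue classes}\label{S:products}

\begin{proposition}\label{P:products}
Outside a negligible event, the following is true. If \eqref{E:rich}
holds, then $\cP(D,K_1)\cup\cP(D,K_2)$ contains $E_6$ pairwise disjoint
sets $\cP$, each of size at most $5E_1$, for which $\Pi(\cP)$ meets at
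least $A/E_5$ residue classes modulo $A$.
\end{proposition}

Fix $J=\lfloor|D|/E_1\rfloor$ disjoint subsets of $D$ of size $E_1$,
which we call \emph{blocks}. They do not depend on the random choices. A
block $B$ is \emph{full for $K$} if $|\cP(B,K)|\geq E_1/(2N^2)$.

We twice use the following consequence of the Cauchy--Schwarz
inequality. If a list of $\sigma$ integers contains at most $C$ ordered
pairs that are congruent modulo $m$, counting the diagonal pairs, then
it meets at least $\sigma^2/C$ classes modulo $m$.

We begin with the factor $R$ of $A$. It has size about $H^k$ but takes
at most $H^2$ values, so averaging over the modulus does not give a good
enough count of congruent pairs. We average over $K_1$ instead, and this
is the reason for the choice $Y=H^k$.

\begin{lemma}\label{L:R}
Let $B$ be a block. The event that $B$ is full for $K_1$ and
$\Pi(\cP(B,K_1))$ meets fewer than $R/E_4$ classes modulo $R$ is
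negligible.
\end{lemma}

\begin{proof}
Let $\Delta$ be the product of the differences $d'-d$ over all $d<d'$ in
$B$. Each difference is at most $4^N$, so $\omega(\Delta)\leq2NE_1^2$. Put
$y=E_1^3$.

An integer $e\geq1$ divides a given $t_i$ with probability at most $k/e$.
Hence the probability that some prime $\ell>y$ divides both $R$ and
$\Delta$ is $O(\omega(\Delta)/y)=O(N/E_1)$. If $\ell>y$ and $\ell^2\mid R$,
then either $\ell^2$ divides some $t_i$, or $\ell$ divides two of the
$t_i$ and therefore both $u$ and $v$. This has probability
$O(\ell^{-2})$, and the sum over $\ell>y$ is $O(1/y)$. By (T1), after
discarding a negligible event we may thus fix $u$ and $v$ such that
$\Omega(R)\leq kw$ and
$$
R'=\prod_{\ell\mid R,\ \ell>y}\ell
\qquad\text{satisfies}\qquad (R',\Delta)=1\ ,\quad R/R'\leq y^{kw}\ .
$$

Let $r=\lceil\sqrt N\rceil$ and $\sigma=\binom{E_1}r$. Then
$\sigma\geq(E_1/r)^r\geq N^{N/2}\geq R'$. To each $r$-element set
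$I\subset B$ we attach the polynomial
$$
F_I(X)=\prod_{d\in I}(a+\eta dX)\ .
$$
A prime $\ell\mid R'$ does not divide $\eta aL\Delta$, so the residues
$-a/(\eta d)$, for $d\in B$, are defined and distinct modulo $\ell$. If
$I\neq I'$, it follows that $F_I-F_{I'}$ is a nonzero polynomial modulo
$\ell$, and so has at most $r$ roots modulo $\ell$. It therefore has at
most $r^{kw}$ roots modulo $R'$. Since $R'\leq k^kY$, the variable $K_1$
lies in a given class modulo $R'$ with probability $O(1/R')$.

Let $C$ be the number of ordered pairs $(I,I')$ with
$F_I(K_1)\equiv F_{I'}(K_1)\pmod{R'}$. Its expectation is at most
$$
\sigma+O(\sigma^2r^{kw}/R')\ll\sigma^2r^{kw}/R'\ .
$$
As $r^{kw}=E_1^{o(1)}$, Markov's inequality gives
$C\leq\sigma^2E_1/R'$ outside a negligible event.

Suppose that this bound holds and that $B$ is full for $K_1$. The number
of sets $I$ for which all $r$ factors of $F_I(K_1)$ are prime is
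$$
\binom{|\cP(B,K_1)|}r\geq
\sigma\Big(\frac{|\cP(B,K_1)|-r}{E_1}\Big)^r\geq\sigma(4N^2)^{-r}\ .
$$
The corresponding values $F_I(K_1)$ belong to $\Pi(\cP(B,K_1))$. The
number of classes they meet modulo $R'$, and hence modulo $R$, is at
least
$$
\frac{\sigma^2(4N^2)^{-2r}}C\geq\frac R{y^{kw}E_1(4N^2)^{2r}}\ .
$$
The last denominator is $\exp(O(\sqrt N(\log N)^3))$, which is less than
$E_4$.
\end{proof}

For the other four factors of $A$, we can average over the modulus.

\begin{lemma}\label{L:generic}
Let $X\in\{Z,Y,S\}$ and $m\in[S]$, and let $\cP$ be a set of at least
$20kN$ primes, none larger than $S$. Choose $n\in[X]$ uniformly at
random. Outside a negligible event, $\Pi(\cP)$ contains at least $n/E_1$
elements that are all congruent modulo $m$ and pairwise incongruent
modulo $n$.
\end{lemma}

\begin{proof}
We may assume that $|\cP|=20kN$. Then $|\Pi(\cP)|=2^{20kN}=S^2$, so there
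is a set $U\subset\Pi(\cP)$ of exactly $X$ elements, all congruent modulo
$m$. We fix $U$ before choosing $n$. The difference of two distinct
elements of $U$ has absolute value at most $S^{20kN}$, and so has
$O(N^2)$ prime factors. It therefore has at most $N^{3w}$ positive
divisors $n$ with $\Omega(n)\leq w$. If $C(n)$ is the number of ordered
pairs in $U$ that are congruent modulo $n$, then
$$
\sum_{n\in[X],\ \Omega(n)\leq w}C(n)\leq X^2+X^2N^{3w}\ .
$$
By~\eqref{E:Omega} and Markov's inequality, $C(n)\leq E_1X$ outside a
negligible event. In that case $U$ meets at least $X/E_1\geq n/E_1$
classes modulo $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:products}]
We list the factors of $A$ in order, and assign a multiplier to each:
\begin{align*}
(m_1,\ldots,m_5)&=(R,K_2,K_1,K_0,s)\ ,\\
(K^{(1)},\ldots,K^{(5)})&=(K_1,K_1,K_2,K_2,K_2)\ .
\end{align*}
For $j\geq2$, the variable $m_j$ is uniformly distributed and is
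independent of $(K^{(j)},m_1,\ldots,m_{j-1})$. Also,
$m_1\cdots m_{j-1}\leq k^kY^3Z\leq S$.

Say that a block $B$ is \emph{$j$-good} if $\Pi(\cP(B,K^{(j)}))$ contains
at least $m_j/E_4$ elements that are all congruent modulo
$m_1\cdots m_{j-1}$ and pairwise incongruent modulo $m_j$. The event that
a given block is full for $K^{(j)}$ but not $j$-good is negligible. For
$j=1$ this is Lemma~\ref{L:R}. For $j\geq2$ it follows from
Lemma~\ref{L:generic}, after conditioning on
$K^{(j)},m_1,\ldots,m_{j-1}$. By Markov's inequality, outside a
negligible event there are at most $J/N^3$ such blocks for each $j$. We
assume this, together with (T3) and~\eqref{E:rich}.

If $J'$ blocks are full for $K^{(j)}$, then \eqref{E:rich} gives
$$
\frac{JE_1}{N^2}\leq|\cP(D,K^{(j)})|\leq J'E_1+\frac{JE_1}{2N^2}+E_1\ .
$$
Thus $J'\geq J/(3N^2)$, and at least $J/(4N^2)$ blocks are $j$-good. This
is more than $5E_6$, because $\log J\gg N/\log N$. We can therefore choose
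$E_6$ quintuples $(B_1,\ldots,B_5)$, with no block used twice, such that
$B_j$ is always $j$-good. To each quintuple we associate
$$
\cP=\bigcup_{j=1}^5\cP(B_j,K^{(j)})\ .
$$
By (T3), each union is disjoint, the resulting $E_6$ sets are pairwise
disjoint, and their elements are coprime to $A$.

Fix a quintuple, and let $U_j\subset\Pi(\cP(B_j,K^{(j)}))$ be a set showing
that $B_j$ is $j$-good. The products $x_1\cdots x_5$ with $x_j\in U_j$
belong to $\Pi(\cP)$. We claim that different choices give different
classes modulo $A$. Suppose otherwise that
$x_1\cdots x_5\equiv x_1'\cdots x_5'\pmod A$, and let $j$ be the first
index with $x_j\neq x_j'$. For $i<j$ we have $x_i=x_i'$, and for $i>j$ we
have $x_i\equiv x_i'\pmod{m_j}$. All these numbers are units modulo
$m_j$, so $x_j\equiv x_j'\pmod{m_j}$, contrary to the choice of $U_j$.
Hence $\Pi(\cP)$ meets at least $A/E_4^5\geq A/E_5$ classes modulo $A$.
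\end{proof}

\section{Construction of the progressions}\label{S:proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Put $E=2E_5$. Given a large $x$, let $N$ be the largest integer for which
$E^7\leq\log x$. The ratio of the values of $E$ at $N+1$ and at $N$ tends
to $1$, so $\log x\sim E^7$. Let $h$ be the largest multiple of $E^3$ with
$Z^{1.72h}\leq x$. Then
\begin{equation}\label{E:h}
h\sim\frac{\log x}{1.72\log Z}\ ,\qquad E^6\leq h\leq E^7=Z^{o(1)}\ .
\end{equation}

For large $N$, the probability in Proposition~\ref{P:primes} exceeds the
total probability of the negligible events in Lemma~\ref{L:typical} and
Proposition~\ref{P:products}. We fix values of $K_0,K_1,K_2,s,u,v$ for
which the conclusions of all three results hold.

Since $E^4\leq E_6$, the sets in Proposition~\ref{P:products} give $E^3$
disjoint \emph{reserves}, each of which is a union of $E$ of those sets.
A reserve contains at most $5E_1E\leq E^2$ primes, and
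Lemma~\ref{L:complete} applies to it.

Let $\cQ$ be the set of primes in $\cP(D_0,K_0)$ that do not divide $A^*$.
Since $\omega(A^*)=O(N)$, we obtain from \eqref{E:D0} and \eqref{E:rich}
that
\begin{equation}\label{E:Q}
|\cQ|\geq Z^{7/20-o(1)}\ .
\end{equation}
The elements of $\cQ$ are at most $3Z^{17/10}<H$, so by (T3) they lie in
no reserve.

Let $G$ be the kernel of the reduction map
$(\Z/A^*\Z)^\times\to(\Z/A\Z)^\times$. It has order at most $\eta qL$, and
it is the direct product of the corresponding kernels at the primes
dividing $\eta qL$. The factors at the primes dividing $\eta q$ have total
order at most $\eta q$. The factor at a prime $\ell\mid L$ has order $\ell$
if $\ell\mid A$, and order $\ell-1$ otherwise. By (T1), the exponent of $G$
is therefore at most
$$
\eta q\,\lambda(L)\,N^{(k+4)w}\leq E_2\ .
$$
By Theorem~\ref{T:groups}(ii), every sequence of $E$ elements of $G$ has
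a nonempty subsequence with product $1$.

Now let $U$ be any $h$-element subset of $\cQ$, and divide it into $E^3$
parts of equal size. As long as at least $E$ parts are unused, apply
Lemma~\ref{L:complete} to the products of $E$ unused parts and to a new
reserve. Each step uses between $1$ and $E$ parts, so there are enough
reserves. We obtain pairwise coprime squarefree integers, all coprime to
$A^*$ and congruent to $1$ modulo $A$. From these we repeatedly remove
nonempty collections whose product is congruent to $1$ modulo $A^*$,
until fewer than $E$ of the integers remain. Let $M=M(U)$ be the product
of all the integers removed. Then $M$ is squarefree and
\begin{equation}\label{E:M}
M\equiv1\pmod{A^*}\ .
\end{equation}
At most $(E-1)+(E-1)E<E^2$ of the parts are absent from $M$. Thus $M$ is
divisible by all but at most $h/E$ of the primes in $U$; in particular,
$M>1$. Its other prime factors, at most $E^5$ in number, come from the
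reserves.

Consider the arithmetic progression $Mp_0,\ldots,Mp_{k-1}$. Every prime
$p\mid M$ satisfies $p-a=\eta dK_j$ for some $d\mid L$ and
$j\in\{0,1,2\}$. So $p-a$ divides $p_i-a$, and by (T2) it is a proper
divisor. Hence $p_i\nmid M$, and $Mp_i$ is squarefree and composite. Both
$p_i-a$ and $q$ divide $A^*$, so \eqref{E:M} gives
$$
Mp_i\equiv a\pmod{p_i-a}\ ,\qquad Mp_i\equiv b\pmod q\ .
$$
Therefore each $Mp_i$ is an $a$-Carmichael number in the required class.
Since $p_i\leq S^2$, we also have by \eqref{E:h} that
$$
Mp_i\leq(3Z^{17/10})^h\,S^{E^5+2}=Z^{(17/10+o(1))h}\leq x\ .
$$
As $p_i$ is the largest prime factor of $Mp_i$, different values of $M$
give disjoint progressions.

It remains to count these values. A given $M$ determines all but at most
$h/E$ elements of $U$, and so arises from at most $|\cQ|^{h/E}$ sets $U$.
By \eqref{E:h} and \eqref{E:Q}, the number of values of $M$ is at least
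$$
\binom{|\cQ|}h|\cQ|^{-h/E}\geq\Big(\frac{|\cQ|^{1-1/E}}h\Big)^h
\geq Z^{(7/20-o(1))h}=x^{35/172-o(1)}\ .
$$
Since $35/172>1/5$, the theorem follows.
\end{proof}

\section{Further questions}

The terms of our progressions share all their prime factors but one, and
the number of these factors tends to infinity. The method does not give
progressions of pairwise coprime Carmichael numbers. Nor does it give
progressions whose terms have three prime factors each, which exist under
the prime $k$-tuples conjecture~\cite{B}. We have not tried to optimize
the exponent $1/5$.

The general problem raised in~\cite{AGP} concerns the condition
$p-a\mid n-a'$, where $a'$ may differ from $a$. To treat it by our
construction, one would replace~\eqref{E:M} by a congruence of the form
$aM\equiv a'$. The proof of Lemma~\ref{L:complete} shows that the
available products cover a subgroup of small index modulo $A$, but it
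does not identify that subgroup. Reaching a prescribed class would
require further information about characters, such as that obtained for
other moduli in~\cite{L}.

\end{document}
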